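\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newcommand\CC{{\mathbb C}}
\newcommand\NN{{\mathbb N}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\kk{\Bbbk}
\newcommand\cO{{\mathcal O}}
\newcommand\cD{{\mathcal D}}
\newcommand\cH{{\mathcal H}}
\newcommand\cJ{{\mathcal J}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Proj{Proj}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\vol{vol}
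\DeclareMathOperator\val{val}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\Ric{Ric}
\DeclareMathOperator\Ass{Ass}
\DeclareMathOperator\dlog{dlog}

\begin{document}

\title{Bernstein--Sato polynomials on normal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the normal complex affine varieties on which every nonzero ideal has a Bernstein--Sato polynomial, and prove that on these varieties all roots are rational. A single function vanishing on the singular locus decides the question. In particular, Bernstein--Sato polynomials exist on every normal $D$-simple variety. An equivalent geometric condition is that the cotangent bundle of the smooth locus has an affine closure with symplectic singularities.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a nonzero complex polynomial. Bernstein \cite{Ber72} showed that there are a nonzero $b(s)\in\CC[s]$ and a differential operator $\delta(s)$, depending polynomially on $s$, such that
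\begin{equation}\label{eq:BS}
\delta(s)\cdot f^{s+1}=b(s)f^s .
\end{equation}
The monic $b$ of least degree is the Bernstein--Sato polynomial $b_f(s)$. Kashiwara \cite{Kas76} determined the nature of its roots, and Budur, Musta\c{t}\u{a} and Saito \cite{BMS06} extended both results to ideals.

\begin{theorem}[\cite{Ber72,Kas76,BMS06}]\label{thm:smooth}
Every nonzero ideal on a smooth complex affine variety has a Bernstein--Sato polynomial, and its roots are negative rational numbers.
\end{theorem}

With Grothendieck's differential operators, \eqref{eq:BS} makes sense on a singular variety, but it may have no solution. This happens on the cone over a smooth plane cubic \cite{BGG72}, and also on the cone over a smooth cubic surface \cite{Mal21}, which has rational singularities. Neither cone has operators of negative degree. Hsiao and Matusevich \cite{HM18} constructed Bernstein--Sato polynomials on normal toric varieties by comparison with a polynomial ring. A comparison of this kind works for all direct summands of polynomial rings \cite{AHN17,AHJ22}. Existence is also known for the graded rings called Bernstein algebras in \cite{AHJ21}, whose rings of operators are required to be simple in a quantitative sense; see also \cite{JL24} and the survey \cite{AJN21}. A different polynomial, defined through the intersection complex, is studied in \cite{Dir25,DP26}.

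We give a necessary and sufficient condition for existence on an arbitrary normal affine variety, and show that it forces rationality.

\begin{notation}\label{not}
\begin{enumerate}
\item $X=\Spec R$ is an irreducible normal affine variety of dimension $d\ge1$ over $\CC$, with function field $K$ and smooth locus $U$. We fix a nonzero $c\in R$ that vanishes on $X\smallsetminus U$.
\item $D$ is the ring of $\CC$-linear differential operators of $R$, filtered by order. By normality, $D=\Gamma(U,\cD_U)$. The ring $R$ is \emph{$D$-simple} if it is a simple $D$-module.
\item $W=T^*U$ and $n=2d$. We write $\lambda$ for the Liouville form of $W$, $\sigma=d\lambda$ for the symplectic form, $\Omega=\sigma^d$ for the volume form, and $\pi$ for the Poisson bivector. The symbol map embeds $\gr D$ in the Poisson algebra
\[
B=\Gamma(W,\cO_W)=\bigoplus_{k\ge0}B_k,\qquad B_k=\Gamma(U,\Sym^kT_U).
\]
\end{enumerate}
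\end{notation}

A normal variety has \emph{symplectic singularities} if its smooth locus carries a symplectic form that extends regularly to a resolution. For $\Spec B$ the form is always $\sigma$.

\begin{theorem*}[Theorem~\ref{thm:main}]
The following are equivalent.
\begin{enumerate}
\item[(a)] Every nonzero ideal of $R$ has a Bernstein--Sato polynomial.
\item[(b)] The function $c$ has a Bernstein--Sato polynomial.
\item[(c)] There are $\delta\in D$ and a nonzero $h\in R$ with $\delta(ch)=h$.
\item[(d)] The algebra $B$ is finitely generated and $\Spec B$ has symplectic singularities.
\end{enumerate}
When they hold, $\gr D=B$, and all roots of all these polynomials are rational.
\end{theorem*}

If $R$ is $D$-simple, then (c) holds with $h=1$. We obtain the following statement, which needs no grading, no regular overring, and no simplicity of the ring $D$. Its last assertion extends a theorem of Lyubeznik \cite{Lyu93} for smooth varieties.

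\begin{theorem*}[Theorem~\ref{thm:Dsimple}]
Let $R$ be a normal $D$-simple domain of finite type over $\CC$. Every nonzero ideal $I\subseteq R$ has a Bernstein--Sato polynomial, with rational roots. Each local cohomology module $H^i_I(R)$ is finitely generated over $D$ and has finitely many associated primes.
\end{theorem*}

We do not extend the negativity assertion of Theorem~\ref{thm:smooth}. That extension would imply that $D$-simplicity is equivalent to (a)--(d).

Section~\ref{s:poles} shows that the poles of differential operators are bounded by the poles of elements of $B$. Section~\ref{s:closure} deduces (c)$\Rightarrow$(d) from a Bochner inequality for $\pi$, and then lifts symbols to operators. The use of Yau's theorem with regularized volume forms is modelled on work of Campana--P\u{a}un \cite{CP16} and Guenancia \cite{Gue16} on tangent sheaves. For quotient varieties, the symbol map and the affine closure of $T^*U$ were studied by Schwarz \cite{Sch95} and Fu--Liu \cite{FL26}. Section~\ref{s:existence} proves existence and rationality together, by means of $p$-curvature. The passage from residues modulo $p$ to rational numbers is the one Katz \cite{Kat70} used for exponents of connections.

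\section{Bernstein--Sato Polynomials on Singular Varieties}

We begin with the definition for ideals and two standard tools.

\begin{definition}[\cite{BMS06,HM18,AHJ22}]\label{def:b}
Let $I\subseteq R$ be generated by nonzero elements $f_1,\dots,f_r$. Its \emph{Bernstein--Sato polynomial} $b_I(s)$, if it exists, is the monic polynomial $b$ of least degree for which $b(s_1+\dots+s_r)\prod_i f_i^{s_i}$ lies in the $D[s_1,\dots,s_r]$-module generated by
\[
\prod_{u_i<0}\binom{s_i}{-u_i}\prod_{i}f_i^{s_i+u_i},\qquad u\in\ZZ^r,\quad \textstyle\sum_i u_i=1 .
\]
\end{definition}

This does not depend on the generators \cite{AHJ22}, and for $r=1$ it is the polynomial of \eqref{eq:BS}.

\subsection{Reduction to one function}
The following device is due to Musta\c{t}\u{a} \cite{Mus22}; for singular rings see \cite{AHJ22}.

\begin{lemma}\label{lem:principal}
If $g=\sum y_if_i\in R[y_1,\dots,y_r]$ has a Bernstein--Sato polynomial, then $b_I$ exists and divides $b_g$.
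\end{lemma}

\begin{proof}
Write the operator in the equation for $g$ as $\sum\delta_{\alpha\beta}(s)y^\alpha\partial_y^\beta$ with $\delta_{\alpha\beta}\in D[s]$. For $a\in\NN^r$, put $s=|a|$ and compare coefficients of $y^a$. This gives
\[
b_g(|a|)f^a=(|a|+1)\sum_{|\beta|=|\alpha|+1}\alpha!\prod_i\binom{a_i}{\alpha_i}\,\delta_{\alpha\beta}(|a|)\cdot f^{a+\beta-\alpha}.
\]
After division by $f^a$ both sides are polynomial in $a$, so we may replace $a_i$ by $s_i$. Finally, $\binom{s_i}{\alpha_i-\beta_i}$ divides $\binom{s_i}{\alpha_i}$ when $\alpha_i>\beta_i$.
\end{proof}

\subsection{Operators in positive characteristic}\label{ss:charp}
Let $Y$ be smooth over a base, let $G$ be a relative simple normal crossing divisor, possibly empty, and put $T_G=T_Y(-\log G)$. Let $\cD_G$ be the enveloping algebra of the Lie algebroid $T_G$. It has an order filtration $F_\bullet$ with $\gr\cD_G=\Sym T_G$. If $G$ is empty we write $\cD_Y$; over $\CC$ this is the usual sheaf of differential operators. We never use divided powers.

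Over a perfect field of characteristic $p$, let $\theta^{[p]}$ denote the $p$th power of $\theta$ as a derivation. There is a ring homomorphism \cite[\S1.3]{BMR08}
\[
\iota:\Sym T_G\to\cD_G,\qquad \iota(a)=a^p\quad(a\in\cO_Y),\qquad \iota(\theta)=\theta^p-\theta^{[p]}\quad(\theta\in T_G).
\]
The logarithmic case follows from the usual one, since $T_G$ is stable under $\theta\mapsto\theta^{[p]}$. When $G$ is empty, every $\xi\in\Sym^kT_Y$ satisfies
\begin{equation}\label{eq:pcurv}
\iota(\xi)\cdot gf^s=(s^p-s)^k\,\xi(\dlog f)^p\,gf^s\qquad(g\in\cO_Y[1/f]).
\end{equation}
It suffices to check this for a vector field $\theta$, which acts as $\theta+sa$ with $a=\theta(f)/f$. By Jacobson's formula, $\iota(\theta)$ acts as $s^pa^p+sa'$ for some function $a'$. It acts as zero when $s=1$, so $a'=-a^p$.

To \emph{spread out} finitely many data is to define them over a finitely generated subring $S\subset\CC$. We enlarge and localize $S$ freely.

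\section{Poles of Differential Operators and Their Symbols}\label{s:poles}

An operator can have a worse pole along a valuation than its principal symbol has. This section shows that some element of $B$ accounts for the pole, at least asymptotically.

\subsection{A compactification of the cotangent bundle}
Resolve a projective closure of $X$ by blowing up outside $U$. We obtain a smooth projective $Y\supset U$ such that $G=Y\smallsetminus U$ is a simple normal crossing divisor and some ample divisor, not necessarily effective, is supported on $G$. Let
\[
P=\Proj_Y\Sym(\cO_Y\oplus T_G),
\]
and let $L$ be the sum of the hyperplane at infinity and the pullback of $G$. Then $L=P\smallsetminus W$ is a reduced simple normal crossing divisor. It supports an ample divisor, so it is big. Put
\[
V_m=H^0(P,mL)=\bigoplus_{k\le m}H^0\big(Y,(\Sym^kT_G)(mG)\big),\qquad
D_m=H^0\big(Y,\cO_Y(mG)\otimes F_m\cD_G\big).
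\]
These are increasing multiplicative filtrations that exhaust $B$ and $D$. Filtering by order gives $\dim D_m\le\dim V_m$. The definitions and this inequality are also valid after reduction modulo $p$.

A \emph{model} is a smooth variety obtained from $P$ by blowing up centres outside $W$, in which the complement of $W$, its \emph{boundary}, has simple normal crossings. A \emph{boundary divisor} is a $\QQ$-divisor supported there, with coefficients of any sign. Every model has an ample boundary divisor, which after scaling is $\le L$. We omit pullbacks of divisors from the notation.

Since $1\in V_m$, the base ideal of $|mL|$ becomes invertible on some model. There we define the semiample boundary divisor
\[
A_m=L-\tfrac1m\operatorname{Fix}|mL|,\qquad 0\le A_m\le L.
\]
Fujita's theorem gives $\limsup A_m^n=\vol(L)$ \cite[\S11.4]{Laz04}. By the orthogonality theorem \cite[Theorem~4.1]{BDPP13}, for ample $\QQ$-divisors $A\le L$ on models, and hence for nef ones, $(A^{n-1}\cdot(L-A))^2$ is at most a fixed multiple of $\vol(L)-A^n$. Along a subsequence, therefore,
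\begin{equation}\label{eq:orth}
A_m^n\to\vol(L),\qquad A_m^{n-1}\cdot(L-A_m)\to0 .
\end{equation}

\begin{lemma}\label{lem:vol}
For every $\eps>0$, the pair $(P,L)$ can be spread out so that $\vol(L_\kk)<\vol(L)+\eps$ on every geometric closed fibre $P_\kk$.
\end{lemma}

\begin{proof}
Spread out $A=A_m$ together with its model, keeping it semiample. Let $A'\le L_\kk$ be an ample $\QQ$-divisor on a birational model dominating the reduction of that model. The Khovanskii--Teissier inequality gives
\[
(A'^n)(A^n)^{n-1}\le(A'\cdot A^{n-1})^n\le(L\cdot A^{n-1})^n .
\]
The supremum of the numbers $A'^n$ is $\vol(L_\kk)$, by Fujita approximation in positive characteristic \cite{Tak07}. Now choose $m$ using \eqref{eq:orth}.
\end{proof}

\subsection{The comparison}
Let $w=\ord_E$ be a divisorial valuation of $K$. On a smooth birational model of $X$, choose local parameters $x_1,\dots,x_d$ at a general point of $E$, with $E=\{x_1=0\}$. Let $\theta_i=x_i\partial_{x_i}$, with symbol $\zeta_i$. For coefficients $a_\alpha\in K$ set
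\[
w\Big(\sum a_\alpha\theta^\alpha\Big)=w\Big(\sum a_\alpha\zeta^\alpha\Big)=\min_\alpha w(a_\alpha).
\]
Since $w(\theta_i(a))\ge w(a)$, we have
\begin{equation}\label{eq:apply}
w(\delta(a))\ge w(\delta)+w(a)\qquad(\delta\in D,\ a\in K).
\end{equation}

\begin{proposition}\label{prop:compare}
Let $t\in\RR$. If $w(\xi)\ge-jt$ for all $j$ and all $\xi\in V_j$, then $w(\delta)\ge-mt$ for all $m\ge1$ and all $\delta\in D_m$.
\end{proposition}

\begin{proof}
Let $\nu:K^*\to\ZZ^d$ give the lexicographically least exponent in the iterated Laurent expansion in $x_1,\dots,x_d$. Its first component is $w$. For a nonzero operator or symbol with coefficients $a_\alpha$, define $\val=(\gamma,\alpha)\in\ZZ^n$, where $\gamma=\min\nu(a_\alpha)$ and $\alpha$ is the lexicographically largest index attaining the minimum. The identity
\[
x^\gamma g(\theta)\,x^{\gamma'}g'(\theta)=x^{\gamma+\gamma'}g(\theta+\gamma')g'(\theta)
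\]
shows that $\val$ is additive on products of operators, as it is on products of symbols. On a finite-dimensional space it takes as many values as the dimension. Both facts hold in any characteristic. In characteristic $p$ we have $\iota(\sum a_\alpha\zeta^\alpha)=\sum a_\alpha^p(\theta^p-\theta)^\alpha$, so
\begin{equation}\label{eq:valp}
\val\iota(\xi)=p\val\xi,\qquad \iota(V_j)\subseteq D_{pj}.
\end{equation}

We use the following theorem on semigroups \cite{KK12,LM09}. Suppose that a semigroup $\Gamma\subset\ZZ^n\times\NN$ generates $\ZZ^{n+1}$, and that its slices satisfy $\Gamma_0=\{0\}$ and $\#\Gamma_j=O(j^n)$. Then the closed convex hull of $\bigcup_{j>0}\Gamma_j/j$ is a compact convex body of volume $\lim\#\Gamma_j/j^n$.

The semigroup $\{(\val\xi,j):0\ne\xi\in V_j\}$ qualifies, because $1\in V_1$ and $B$ has fraction field $\CC(W)$. Its body $\Delta$ has volume $\vol(L)/n!$, and the first coordinate is at least $-t$ on $\Delta$. It suffices to prove that $\val(\delta)/m\in\Delta$ for nonzero $\delta\in D_m$.

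Suppose not. There are then $\eps>0$ and finitely many $\xi_i\in V_{j_i}$ such that the convex hull of $\val(\delta)/m$ and the points $\val(\xi_i)/j_i$ has volume greater than $(\vol(L)+\eps)/n!$. Choose a nonzero $g\in R$ such that all $gx_i$ and $g\theta_i$ lie in $D$. Spread out $\delta,\xi_i,g,gx_i,g\theta_i$ and the local parameters, so that Lemma~\ref{lem:vol} applies. After inverting finitely many leading coefficients, the values of these elements are preserved on a geometric closed fibre over $\kk$.

Consider the semigroup of the spaces $D_{j,\kk}$ of operators on this fibre. It generates $\ZZ^{n+1}$, because of the elements $1,g,gx_i,g\theta_i$. By \eqref{eq:valp}, its body contains the convex hull above. On the other hand $\dim D_{j,\kk}\le h^0(P_\kk,jL_\kk)$, so its body has volume at most $\vol(L_\kk)/n!$. This contradicts Lemma~\ref{lem:vol}.
\end{proof}

\section{The Affine Closure of the Cotangent Bundle}\label{s:closure}

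Our aim here is to prove that (c) implies (d), and that (d) implies $\gr D=B$.

\subsection{Boundary valuations}
A \emph{boundary valuation} is a divisorial valuation $v=\ord_E$ of $\CC(W)$ whose centre on $P$ lies in $L$. We identify $E$ with $v$, and write $v(A)$ for the coefficient of $E$ in the pullback of a divisor $A$. Define
\begin{gather*}
\ell(v)=v(L),\qquad a(v)=1+\ord_E\Omega,\qquad
e(v)=\max_{g,h\in\CC(W)^*}\big(v(g)+v(h)-v(\{g,h\})\big),\\
\varphi_m(v)=v(A_m)=\max_{\xi\in V_m}\frac{-v(\xi)}m,\qquad \varphi(v)=\sup_m\varphi_m(v).
\end{gather*}
Thus $e(v)$ is the pole order of $\pi$ along $E$ as a section of $\wedge^2T(-\log E)$, and $0\le\varphi_m\le\varphi\le\ell$. Write $e^+=\max(e,0)$. If $A\le L$ is a boundary divisor and $|mA|$ is base point free, then $v(A)\le\varphi_m(v)$.

\begin{lemma}\label{lem:C}
There is a constant $C>0$ such that, for all boundary valuations $v$ and all $m\ge1$:
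\begin{enumerate}
\item $a(v)\ge-C\ell(v)$;
\item $\varphi(v)-\varphi_m(v)\le C\ell(v)/m$;
\item $e(v)\le C\ell(v)$ if $v$ is a boundary component $E$ of a model on which $A_m$ is defined, and $A_m^{n-1}\cdot E>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $(P,L)$ is log canonical.

For (2), fix an integral boundary divisor $H$ on $P$ with $H$ and $H+L$ very ample. Put $N=\operatorname{div}\Omega+(n+1)H$, and choose an integer $k$ with $-kL\le N\le kL$. Let $\cJ=\cJ(\|mL\|)$ be the asymptotic multiplier ideal. The sheaf $\cO(N+mL)\otimes\cJ$ is globally generated, and $\cJ^j$ contains the base ideal of $|jmL|$ for every $j$ \cite[\S11.2]{Laz04}. The second fact gives $v(\cJ)\le m(\ell-\varphi)(v)$. The first then gives $\xi\in H^0(N+mL)\subseteq V_{m+k}$ with
\[
-v(\xi)\ge m\varphi(v)+v(N)\ge(m+k)\varphi(v)-2k\ell(v).
\]
This proves (2) for indices greater than $k$. For the others use $\varphi\le\ell$.

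For (3), take general $g_0,\dots,g_{n-1}\in V_m$. They have value $-m\varphi_m(v)$, and the $g_i/g_0$ restrict to a transcendence basis of $\CC(E)$. General sections of $H$ and $H+L$, viewed as functions, have values $-v(H)$ and $-v(H)-\ell(v)$. So one of them, say $h$, has $0<|v(h)|=O(\ell(v))$. The forms $\dlog h$ and $\dlog(g_i/g_0)$ are a basis of the logarithmic $1$-forms at the generic point of $E$. There is a fixed $k'$ with $\{V_i,V_j\}\subseteq V_{i+j+k'}$ for all $i,j$. By (2),
\[
-v\Big(\frac{\{g_i,g_j\}}{g_ig_j}\Big)\le(2m+k')\varphi(v)-2m\varphi_m(v)=O(\ell(v)).
\]
The same bound holds for the pairs $h,g_i$, since $h$ lies in a fixed $V_j$. All constants are independent of $v$ and $m$.
\end{proof}

\begin{lemma}\label{lem:eta}
If $\delta(ch)=h$ for some $\delta\in D$ and nonzero $h\in R$, then there is $\eta>0$ such that $\varphi(v)+e^+(v)\ge\eta\,\ell(v)$ for all boundary valuations $v$.
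\end{lemma}

\begin{proof}
Let $\delta\in D_m$ with $m\ge1$, and put $t=\varphi(v)+e^+(v)$. We claim that $v(c)\le mt$. This is clear if $w=v|_K$ is trivial. Otherwise $w$ is a positive multiple of a divisorial valuation, by Abhyankar's inequality, and the notation of Proposition~\ref{prop:compare} applies.

Let $\xi=\sum_{|\alpha|=k}a_\alpha\zeta^\alpha\in V_j$ be homogeneous, so $k\le j$. We have $x_i^{-1}\{x_i,\cdot\}=\pm\partial/\partial\zeta_i$, and this derivation lowers $v$ by at most $e(v)$. Hence
\[
w(a_\alpha)\ge v(\xi)-ke^+(v)\ge-jt .
\]
Since $V_j$ is graded, Proposition~\ref{prop:compare} gives $w(\delta)\ge-mt$. By \eqref{eq:apply}, $w(\delta)\le-w(c)$, and the claim follows.

The affine open set $T^*X_c\subseteq W$ has coordinate ring generated by $1/c$ and finitely many $\xi_i\in B$. Resolve the map from $P$ to projective space given by $1$ and these generators. The pullback of the hyperplane at infinity has support containing the preimage of $L$. Thus $\ell(v)$ is at most a fixed multiple of $\max(0,v(c),-v(\xi_i))$, and so at most a fixed multiple of $t$.
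\end{proof}

\subsection{An estimate for the Poisson bivector}
The next proposition bounds $e$ from above. It does not assume (c).

\begin{proposition}\label{prop:bochner}
There is a constant $C'$ with the following property. Let $P_1$ be a model on which $A_m$ is defined, let $H$ be an ample boundary divisor on $P$, and let $M,\tau\ge0$ be real. Suppose that
\[
q(v):=a(v)+M\varphi_m(v)-\tau v(H)
\]
is positive on all boundary components of $P_1$. Then each of these components satisfies
\[
e(v)\le(C+2)\varphi(v)+M\big(\varphi(v)-\varphi_m(v)\big)+C'(M+1)\,q(v).
\]
\end{proposition}

\begin{proof}
Since $P_1$ with its reduced boundary is log canonical,
\begin{equation}\label{eq:allv}
q(v)\ge\sum_{E\subset P_1}v(E)\,q(E)>0
\end{equation}
for every boundary valuation $v$, the sum being over boundary components.

Normalize $dd^c$ so that $dd^c\log|z|^2=[z=0]$. A \emph{potential} of a boundary divisor $A=\sum A_EE$ on a model is a smooth function $u$ on $W$ such that $u+\sum A_E\log|z_E|^2$ is locally smooth, where the $z_E$ are local equations. As a current on the model, $dd^cu$ is a smooth form in $c_1(A)$ minus $[A]$. We write $s_E$ for the canonical section of $\cO(E)$, and measure it with a smooth metric.

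Fix a potential $u_L$ of $L$ on $P$, plurisubharmonic (psh) potentials $u_m,u_H$ of $A_m,H$, and a K\"ahler form $\omega_P$ on $P$. Put
\[
\Lambda=C+M+2,\qquad \mu=\exp(\tau u_H-Mu_m)\,|\Omega|^2 .
\]
On any model dominating $P_1$, the measure $\mu$ is $\prod\|s_E\|^{2(q(E)-1)}$ times a smooth positive volume form. In particular it is finite.

We also need a barrier. Choose $0<\gamma'<1$ smaller than $q(E)$ for all boundary components $E$ of $P_1$. Add $\sum\|s_E\|^{2\gamma'}$ to a large multiple of a K\"ahler potential of an ample boundary divisor on $P_1$, and multiply the sum by a small positive rational number. We obtain a psh function $\rho$ on $W$. It differs by a bounded function from a potential of a boundary divisor $A'\le L$, whose coefficients are as small as we wish. The form $(dd^c\rho)^n$ dominates a positive multiple of $\prod\|s_E\|^{2(\gamma'-1)}$ times a smooth volume form. Hence $(dd^c\rho)^n/\mu\to\infty$ at the boundary.

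\smallskip\noindent\emph{Step 1: K\"ahler metrics.}
On a model $P'$, let $\Pi=\sum e^+(E)E$, summed over the boundary. Then $\pi$ is a regular section of $(\wedge^2T_{P'})(\Pi)$. For $\eps_1>0$ there are a model $P'$ dominating $P_1$ and an ample boundary divisor $A\le L$ on $P'$ such that
\begin{equation}\label{eq:A}
A^n\ge\tfrac12\vol(L),\qquad A^{n-1}\cdot\big((L-A)+(\Pi-CL)^+\big)\le\eps_1 .
\end{equation}
Indeed, $A_j^{n-1}\cdot(\Pi-CL)^+=0$ by Lemma~\ref{lem:C}(3). Choose $j$ by \eqref{eq:orth}, and move $A_j$ slightly towards an ample boundary divisor $\le L$.

For each boundary component $E$ of $P'$, let $\chi_E=\log(1+\eps\|s_E\|^{-2})$. This is a nonnegative potential of $E$. The form
\[
\mu_\eps=\mu\exp\Big(\sum(q(E)-1)\chi_E\Big)
\]
is smooth and positive on $P'$. As $\eps\to0$ it converges to $\mu$ in $L^1$ and locally uniformly on $W$, and it stays bounded in $L^r$ for some $r>1$. By Yau's theorem \cite{Yau78}, $A$ has a potential $\psi$ such that $\omega=dd^c\psi$ extends to a K\"ahler form on $P'$ with
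\[
\omega^n=c_\eps\mu_\eps,\qquad \sup_W(\psi-u_L)=0 .
\]
For small $\eps$, the constant $c_\eps$ lies in a compact subinterval of $(0,\infty)$ that is independent of $P'$ and $A$.

The function $\psi-u_L$ extends to a normalized quasi-psh function on $P$, with a fixed lower bound on its complex Hessian. By uniform Skoda integrability \cite{GZ17}, there is $\alpha>0$, depending only on $P$ and $u_L$, such that the first of the integrals
\begin{equation}\label{eq:bounded}
\int_W \exp\big(-\alpha(\psi-u_L)\big)\,\omega_P^n,\qquad \int_W\omega\wedge\omega_P^{n-1}
\end{equation}
is bounded independently of all choices. So is the second, because $A\le L$.

\smallskip\noindent\emph{Step 2: the Bochner inequality.}
Fix a K\"ahler form $\omega_0$ on $P'$. On $W$, the form $dd^c\chi_E$ is the sum of a semipositive form and $\eps/(\|s_E\|^2+\eps)$ times the curvature of $\cO(E)$. Also
\[
\Ric\omega=M\,dd^cu_m-\tau\,dd^cu_H+\sum(1-q(E))\,dd^c\chi_E .
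\]
Let $\beta_\eps$ be a sufficiently large multiple, independent of $\eps$, of $\sum_E\eps(\|s_E\|^2+\eps)^{-1}\omega_0$. Then
\[
\beta=M\,dd^cu_m+\sum dd^c\chi_E+\beta_\eps
\]
satisfies $\beta\ge0$ and $\beta\ge\Ric\omega$ on $W$. The mean curvature of $\wedge^2T$ has as eigenvalues the sums of two Ricci eigenvalues, which are at most $\tr_\omega\beta$. Bochner's inequality therefore gives
\[
\tr_\omega dd^c\log|\pi|^2_\omega\ge-\tr_\omega\beta\quad\text{on }W .
\]

For fixed $P'$ and $A$, the $L^r$ bound and Ko\l odziej's estimate \cite{Kol98} show that $\omega$ has local potentials bounded independently of $\eps$. By the Chern--Levine--Nirenberg inequality, the integrals $\int|\log\|s_E\||\,\omega_0\wedge\omega^{n-1}$ are then bounded. Splitting the domain at $\|s_E\|^2=\sqrt\eps$, we get
\begin{equation}\label{eq:err}
\int\beta_\eps\wedge\omega^{n-1}\to0\qquad(\eps\to0).
\end{equation}

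Now consider
\[
F=\log|\pi|_\omega^2+Mu_m+\sum\chi_E+\rho-\Lambda\psi .
\]
It is a difference of quasi-psh functions on $P'$. The part of the current $dd^cF$ carried by the boundary is at least
\[
\Lambda A-\Pi-MA_m-\sum E-A'\ \ge\ -\Lambda(L-A)-(\Pi-CL)^+,
\]
since $A_m$, $\sum E$ and $A'$ are all $\le L$. Hence, as measures on $P'$,
\[
dd^cF\wedge\omega^{n-1}\ge h\,\omega^n-\nu,\qquad
h=\frac{dd^c\rho\wedge\omega^{n-1}}{\omega^n}\Big|_W-\Lambda,
\]
where $\nu\ge0$ has mass $\|\nu\|\le\Lambda\eps_1+\int\beta_\eps\wedge\omega^{n-1}$ by \eqref{eq:A}. It follows that
\begin{equation}\label{eq:comparison}
\int_{\{F>t\}}h\,\omega^n\le\|\nu\|\qquad(t\in\RR).
\end{equation}
To see this, smooth the inequality of measures with the heat kernel of $\omega$, which preserves positivity and mass and commutes with the Laplacian. For the smoothed function $\tilde F$ and a smooth increasing $\chi:\RR\to[0,1]$, Stokes' theorem gives $\int\chi(\tilde F)\,dd^c\tilde F\wedge\omega^{n-1}\le0$. Remove the smoothing, and let $\chi$ tend to the indicator function of $(t,\infty)$.

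\smallskip\noindent\emph{Step 3: a tail estimate.}
We have $h\ge-\Lambda$ everywhere, and $h\ge((dd^c\rho)^n/\omega^n)^{1/n}-\Lambda$ by the inequality of arithmetic and geometric means. So there is a compact set $\Xi\subset W$, independent of $P'$, $A$ and small $\eps$, such that $h\ge1$ outside $\Xi\cup\{\mu_\eps>2\mu\}$. The second set has $\mu_\eps$-measure at most $2\|\mu_\eps-\mu\|_{L^1}$.

Take a sequence of these data with $\eps_1\to0$. At each stage choose $\eps$ so small that, along the sequence, $\|\nu\|\to0$, $\sum\chi_E\to0$ locally uniformly on $W$, and $\mu_\eps\to\mu$ in $L^1$ and locally uniformly. This is possible by \eqref{eq:err}. Then \eqref{eq:comparison} gives
\[
\mu\{F>t\}\le(\Lambda+1)\,\mu(\Xi\cap\{F>t\})+o(1).
\]
On $\Xi$ we have $F\le2\log\tr_{\omega_P}\omega-\Lambda(\psi-u_L)+O(1)$. Put $\gamma=\min(1/4,\alpha/2\Lambda)$. By \eqref{eq:bounded} and the Cauchy--Schwarz inequality, $\int_\Xi\exp(\gamma F)\,\mu$ is bounded. Therefore, along the sequence,
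\begin{equation}\label{eq:tail}
\limsup\,\mu\{F>t\}\le C_1\exp(-\gamma t),
\end{equation}
with $C_1$ independent of $t$.

\smallskip\noindent\emph{Step 4: a lower bound near the boundary.}
Let $v=\ord_E$ be a boundary component of $P_1$, and omit $v$ from $q(v)$, $e(v)$, $\varphi(v)$, $\varphi_m(v)$. Take coordinates $z_1,\dots,z_n$ near a closed unit polydisc centred at a general point of $E$. We may assume that the boundary there is $\{z_1=0\}$, and that $z_1^{e}\pi$ vanishes nowhere as a logarithmic bivector. Let $\omega_{\log}$ be the Euclidean form in $\log z_1,z_2,\dots,z_n$. For small $r$ put
\[
N_r=\{r<|z_1|<2r,\ |z_k|<\tfrac12\text{ for }k>1\},\qquad \vartheta=-\log r^2 .
\]
The constants below are independent of $r$. For each $r$, the estimates hold far enough along the sequence.

Since $v(A)\le\varphi$, the function $\tilde\psi=\psi+\varphi\log|z_1|^2$ extends as a psh function off a subset of codimension two, and hence to the polydisc. It is uniformly bounded above on $|z_1|=1$, and so everywhere by the maximum principle. Its mean over $|z_1|=r$ is convex and increasing in $\log r$, and is bounded below at $r=1/2$ by \eqref{eq:bounded}. The mean is therefore at least $-O(\vartheta)$. It follows that $\tilde\psi$ has $L^1(\omega_{\log}^n)$-norm $O(\vartheta)$ on $\{r/2<|z_1|<4r\}$. Integration by parts against a cutoff gives
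\[
\int_{N_r}\omega\wedge\omega_{\log}^{n-1}=O(\vartheta).
\]

Thus, on at least half of $N_r$, all eigenvalues of $\omega$ relative to $\omega_{\log}$ are $O(\vartheta)$. Both $\omega^n$ and $\mu$ are comparable to $\exp(-q\vartheta)\,\omega_{\log}^n$ on $N_r$. On the same half, every eigenvalue is therefore at least a positive multiple of $\exp(-q\vartheta)\vartheta^{1-n}$. There $\log|\pi|^2_\omega\ge(e-2q)\vartheta-O(\log\vartheta)$. Since $\chi_E\ge0$ and $\psi\le\varphi\vartheta+O(1)$, we obtain
\[
F\ge\big(e-2q+M\varphi_m+v(A')-\Lambda\varphi\big)\vartheta-O(\log\vartheta)
\]
on a set of $\mu$-measure at least a positive multiple of $\exp(-q\vartheta)$. Compare with \eqref{eq:tail} for fixed $r$, and then let $r\to0$. We get
\[
\gamma\big(e-2q+M\varphi_m+v(A')-\Lambda\varphi\big)\le q .
\]
The number $\gamma$ does not depend on $A'$, which can be arbitrarily small. Since $2+1/\gamma=O(M+1)$, the proposition follows.
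\end{proof}

\subsection{Finite generation}
Suppose for the moment that $B$ is finitely generated, and put $Z=\Spec B$. This is a normal variety. Localizing at elements of $R$ shows that the preimage of $U$ in $Z$ is $W$. The complement $Z\smallsetminus W$ has codimension at least two, because $\cO(Z)=\cO(W)$. In particular, $\sigma$ extends to a symplectic form on $Z_{\rm reg}$, and $\Omega$ trivializes $K_Z$. By \cite[Theorem~6]{Nam01}, $Z$ has symplectic singularities if and only if it is rational Gorenstein, or equivalently klt.

\begin{proposition}\label{prop:fg}
If $\delta(ch)=h$ for some $\delta\in D$ and nonzero $h\in R$, then $B$ is finitely generated and $Z$ has symplectic singularities.
\end{proposition}

\begin{proof}
Choose an ample boundary divisor $H$ on $P$ and a rational $\kappa>0$ such that $H+\kappa L$ is ample and $\le L$. For sufficiently divisible $m$ we have $\varphi_m(v)-v(H)\ge\kappa\ell(v)$. Let $M$ be a large integer, let $m$ be sufficiently divisible and large compared with $M$, and let $P_1$ be a model on which $A_m$ is defined. We claim that
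\begin{equation}\label{eq:klt}
a(v)+M\varphi_m(v)>0
\end{equation}
for all boundary components of $P_1$.

Otherwise the number
\[
\tau_0=\max_v\frac{-a(v)-M\varphi_m(v)}{\varphi_m(v)-v(H)},
\]
taken over these components, lies in $[0,C/\kappa]$. Let $v$ attain the maximum. Then $M\varphi_m(v)\le-a(v)\le C\ell(v)$, so Lemma~\ref{lem:C} gives
\[
\varphi(v)\le(C/M+C/m)\,\ell(v).
\]
For $\tau>\tau_0$, Proposition~\ref{prop:bochner} applies with $M+\tau$ in place of $M$, and $q(v)\to0$ as $\tau\to\tau_0$. Hence
\[
e(v)\le(C+2)\varphi(v)+(M+C/\kappa)\,C\ell(v)/m .
\]
For $m\gg M\gg0$ these two bounds contradict Lemma~\ref{lem:eta}. This proves the claim. As in \eqref{eq:allv}, inequality \eqref{eq:klt} then holds for every boundary valuation.

Let $G_1$ be the reduced boundary of $P_1$, and let $\eps>0$ be small and rational. Since $A_m$ is semiample, there is a klt pair $(P_1,\Delta)$ with $\Delta\sim_\QQ(1-\eps)G_1+MA_m$. We have
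\[
K_{P_1}+\Delta\sim_\QQ\Theta:=\sum_E\big(a(E)+M\varphi_m(E)-\eps\big)E ,
\]
and $\Theta$ is effective with support $G_1$. The canonical ring of a projective klt pair is finitely generated \cite[Corollary~1.1.2]{BCHM10}. Thus the section ring of a multiple of $\Theta$ is finitely generated, and so is its quotient $B=\bigcup_kH^0(P_1,k\Theta)$.

Finally, a divisorial valuation with centre in $Z\smallsetminus W$ is a boundary valuation that is nonnegative on $B$. It has $\varphi_m=0$, so $a>0$ by \eqref{eq:klt}. Hence $Z$ is klt.
\end{proof}

\subsection{Lifting symbols}
In this subsection we assume that $B$ is finitely generated and that $Z$ has symplectic singularities.

\begin{lemma}\label{lem:codim}
The singular locus of $Z$ has codimension at least four.
\end{lemma}

\begin{proof}
Its components have even codimension \cite{Kal06}. Suppose that one of them, $\Sigma$, has codimension two. It lies over $X\smallsetminus U$. Choose $c_1,c_2\in R$ whose common zero set has codimension two in $X$ and contains $X\smallsetminus U$. Near a general point of $\Sigma$, their common zero set in $Z$ is $\Sigma$.

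Near such a point, $Z$ is analytically $(\CC^2/\Gamma)\times\CC^{n-2}$ with $\Gamma\subset\mathrm{SL}_2$ finite and nontrivial \cite{Rei80}. On the smooth cover, $\sigma$ extends to a $\Gamma$-invariant symplectic form, so the fixed locus $\Sigma$ is symplectic. The map $(c_1,c_2)$ is flat on the cover. Since $\{c_1,c_2\}=0$, we have $dc_1\wedge dc_2\wedge\sigma^{d-1}=0$, and so $\sigma^{d-1}$ vanishes on the smooth fibres. Integration of a compactly supported form over the fibres of a flat map is continuous. Applied to a cutoff times $\sigma^{d-1}\wedge\bar\sigma^{d-1}$, this shows that $\sigma^{d-1}$ vanishes on $\Sigma$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:lift}
We have $\gr D=B$. In particular, $D$ is left and right Noetherian.
\end{proposition}

\begin{proof}
Let $Z'=Z_{\rm reg}$ and $\cH=\cH^2_{Z'\smallsetminus W}(\cO_{Z'})$, a $\cD_{Z'}$-module. As $Z$ is Cohen--Macaulay, Lemma~\ref{lem:codim} gives $H^1(Z',\cO)=H^2(Z',\cO)=0$. Hence
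\begin{equation}\label{eq:H}
H^0(Z',\cH)=H^1(W,\cO_W)=\bigoplus_{k\ge0}H^1(U,\Sym^kT_U).
\end{equation}
The de Rham complex of $\cH$ is exact in degrees $0$ and $1$. Indeed, $\cH$ is the lowest local cohomology sheaf that can be nonzero. So on an affine open subset of $Z'$, these two cohomology groups embed in de Rham cohomology with supports in $Z'\smallsetminus W$, in degrees $2$ and $3$. The latter vanishes because the support has real codimension at least four.

We show by induction on $r\ge1$ that, for every $k$, each $\xi\in B_k$ lifts to a section of $F_k\cD_U/F_{k-r}\cD_U$. This is trivial for $r=1$. Assume it for $r$, and choose local lifts $\delta_i$ of $\xi$ on an affine cover, with $\delta_j-\delta_i$ of order at most $k-r$. The symbols of these differences define
\[
o(\xi)\in H^1(U,\Sym^{k-r}T_U),
\]
the obstruction to the next step. It is independent of the choices. In fact, two choices differ by a section of $F_{k-1}/F_{k-r}$, which lifts to $F_{k-1}/F_{k-r-1}$ by the inductive hypothesis applied to its successive symbols.

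Taking products and commutators of local lifts shows that $o$ is a derivation of degree $-r$ and that
\[
o\{\xi,\xi'\}=\{\xi,o(\xi')\}-\{\xi',o(\xi)\}.
\]
Through $\sigma$, therefore, $o$ is a closed $1$-form on $Z'$ with values in $\cH$. Its local primitives exist and are unique, so $o=\{\cdot,h\}$ for some $h\in H^0(Z',\cH)$. The bracket has degree $-1$, so we may replace $h$ by its component of degree $1-r$. If $r\ge2$, this component is zero by \eqref{eq:H}.

If $r=1$, choose volume forms on the members of the cover, with transition functions $u_{ij}$. Take $\delta_i$ with formal adjoint $(-1)^k\delta_i$ for the $i$th volume form. Then $\delta_j-\delta_i$ has symbol $\pm\frac12\{\xi,u_{ij}\}/u_{ij}$. The line bundle on $W$ defined by the $u_{ij}$ extends to the smooth variety $Z'$, so this cocycle is a coboundary locally on $Z'$. By \eqref{eq:H}, again $o=0$.
\end{proof}

\section{Existence and Rationality}\label{s:existence}

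We first turn the geometry of $Z$ into an identity among symbols. Reduction modulo $p$ then turns that identity into a functional equation.

\subsection{The graph of a logarithmic differential}

\begin{lemma}\label{lem:graph}
Assume {\rm(d)}, and let $f\in R$ be nonzero. There are $N\ge0$ and $\xi_k\in B_k$ such that
\begin{equation}\label{eq:unit}
f\sum_{k=0}^N\xi_k(\dlog f)=1 .
\end{equation}
\end{lemma}

\begin{proof}
The image of the homomorphism $B\to R_f$, $\xi\mapsto\xi(\dlog f)$, is the coordinate ring of the closure in $Z$ of the graph of $\dlog f$ over $U_f$. We must show that $f$ has no zero on this closure.

If it has one, there is a map from a smooth pointed curve to $Z$ that sends the generic point into the graph and the marked point into $\{f=0\}$. Lift it to a log resolution of $Z$ that is an isomorphism over $W$. The Liouville form $\lambda$ extends to $Z_{\rm reg}$. Differential forms on the smooth locus of a klt variety extend to its log resolutions \cite[Theorem~1.4]{GKKP11}, so $\lambda$ pulls back to a regular form on the curve. But this pullback is $\dlog f$, which has a pole at the marked point.
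\end{proof}

\subsection{The functional equation}

\begin{proposition}\label{prop:b}
Assume {\rm(d)}. Then every nonzero $f\in R$ has a Bernstein--Sato polynomial, and its roots are rational.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:lift}, we may choose finitely many operators whose symbols generate $B$. Spread them out, together with $X$, $U$, $Z$, $f$ and \eqref{eq:unit}, over a regular ring $S$. We may assume that $Z_S$ is flat over $S$ with normal fibres, and that the complement of $T^*U_S$ has codimension at least two in each fibre. Then $B_S=\cO(T^*U_S)$, and $B_S\otimes\kk=\cO(T^*U_\kk)$ for each residue field $\kk$ at a closed point of $\Spec S$. The ring $D_S=\Gamma(U_S,\cD_{U_S})$ has $\gr D_S=B_S$, since the generators lift. Comparing associated graded rings gives
\begin{equation}\label{eq:basechange}
D_S\otimes\CC=D,\qquad D_\kk:=D_S\otimes\kk=\Gamma(U_\kk,\cD_{U_\kk}).
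\end{equation}

Let $M_j=D_S[s]f^{s+j}$ for $j\in\ZZ$, and let $Q=M_0/M_1$. The union of the $M_j$ is $M_{-\infty}=R_S[1/f,s]f^s$. The shift $s\mapsto s+1$ identifies all the quotients $M_j/M_{j+1}$ as $S$-modules. With its order filtration, $Q$ has an associated graded module that is cyclic over $B_S[s]$. By generic freeness we may assume that $Q$ is flat over $S$. Then each $M_{-\infty}/M_j$ is flat, so $M_j\otimes\kk$ embeds in $M_{-\infty}\otimes\kk$. Consequently
\[
Q\otimes\kk=D_\kk[s]f^s\big/D_\kk[s]f^{s+1}.
\]

Let $p$ be the characteristic of $\kk$. The operators $\iota(\xi_k)$ belong to $D_\kk$ by \eqref{eq:basechange}. Formula \eqref{eq:pcurv} and the $p$th power of \eqref{eq:unit} give
\[
\sum_{k=0}^N(s^p-s)^{N-k}\,\iota(\xi_k)\cdot f^{s+p}=(s^p-s)^Nf^s .
\]
Thus $(s^p-s)^N$ annihilates $Q\otimes\kk$, for every closed point of $\Spec S$.

Now let $\alpha\notin\QQ$ be an element of a field extension of $\CC$. Put $S'=S[\alpha]$ and $Q'=Q\otimes_{S[s]}S'$, where $s\mapsto\alpha$. By generic freeness again, $Q'$ is free over a dense open subset of $\Spec S'$. This subset has a closed point, of some characteristic $p$, at which $\alpha^p\ne\alpha$. That is clear when $\alpha$ is transcendental over $\QQ$. When $\alpha$ is algebraic it follows from Kronecker's theorem: an irreducible polynomial over $\QQ$ that splits modulo almost all primes is linear. The fibre of $Q'$ at this point is zero. Hence $Q'\otimes\operatorname{Frac}S'=0$.

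Taking $\alpha$ transcendental over $\CC$ shows that $Q\otimes\CC=D[s]f^s/D[s]f^{s+1}$ is a torsion $\CC[s]$-module. So $b_f$ exists, and it generates the annihilator of this module in $\CC[s]$. If $\alpha$ is a root of $b_f$, then $Q\otimes\CC$ has nonzero quotient by $s-\alpha$. The previous paragraph forces $\alpha\in\QQ$.
\end{proof}

\subsection{The main theorems}

\begin{theorem}\label{thm:main}
With Notation~\ref{not}, the following are equivalent.
\begin{enumerate}
\item[(a)] Every nonzero ideal of $R$ has a Bernstein--Sato polynomial.
\item[(b)] The function $c$ has a Bernstein--Sato polynomial.
\item[(c)] There are $\delta\in D$ and a nonzero $h\in R$ with $\delta(ch)=h$.
\item[(d)] The algebra $B$ is finitely generated and $\Spec B$ has symplectic singularities.
\end{enumerate}
When they hold, $\gr D=B$, and $b_I(s)$ has rational roots for every nonzero ideal $I\subseteq R$.
\end{theorem}

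\begin{proof}
Clearly (a) implies (b). Given (b), specialize the functional equation to an integer $j\ge0$ with $b_c(j)\ne0$; this gives (c) with $h=c^j$. Proposition~\ref{prop:fg} is (c)$\Rightarrow$(d), and Proposition~\ref{prop:b} gives (d)$\Rightarrow$(b). Under these conditions $\gr D=B$, by Proposition~\ref{prop:lift}.

Condition (c) passes from $R$ to $R[y_1,\dots,y_r]$, with the same $c$, $\delta$ and $h$. So Proposition~\ref{prop:b} applies to that ring as well. Lemma~\ref{lem:principal} now gives (a) and the rationality of the roots.
\end{proof}

\begin{theorem}\label{thm:Dsimple}
Let $R$ be a normal $D$-simple domain of finite type over $\CC$. Every nonzero ideal $I\subseteq R$ has a Bernstein--Sato polynomial, with rational roots. Each $H^i_I(R)$ is finitely generated over $D$ and has finitely many associated primes.
\end{theorem}

\begin{proof}
Since $D\cdot c=R$, Theorem~\ref{thm:main} applies. For nonzero $f\in R$, the functional equation shows that $R_f=D\cdot f^{-j}$ for large $j$. As $D$ is Noetherian, the \v{C}ech complex shows that $M=H^i_I(R)$ is finitely generated over $D$. Choose a good filtration of $M$. Then
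\[
\Ass_RM\subseteq\Ass_R\gr M=\{\mathfrak p\cap R:\mathfrak p\in\Ass_B\gr M\},
\]
and the last set is finite because $B$ is Noetherian.
\end{proof}

The same proof gives the assertions on local cohomology whenever (a)--(d) hold. In the other direction, every nonzero $D$-stable ideal of $R$ contains a power of $c$, because $X_c$ is smooth. So if $b_c$ exists and has no root in $\NN$, then $R$ is $D$-simple.

\begin{example}
Let $R=\CC[x_1,\dots,x_k,y_1,\dots,y_k]/(\sum x_iy_i)$ with $k\ge2$, and take $c=x_1$. Let $\theta$ be the Euler operator. The operator
\[
\delta=(\theta+k-1)\partial_{x_1}-y_1\sum_i\partial_{x_i}\partial_{y_i}
\]
preserves the defining ideal, and $\delta(x_1)=k-1$. By Theorem~\ref{thm:main}, this one equality implies that every nonzero ideal of $R$ has a Bernstein--Sato polynomial with rational roots. For $f=x_1$, the symbol $\xi\in B_2$ of $\delta$ satisfies $f\,\xi(\dlog f)=1$, which is \eqref{eq:unit} with $N=2$. The proof of Proposition~\ref{prop:b} then gives the annihilator $(s^p-s)^2$ modulo $p$. Over $\CC$, a direct computation gives $\delta\cdot x_1^{s+1}=(s+1)(s+k-1)\,x_1^s$.
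\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[AHJ21]{AHJ21} J.~\`Alvarez Montaner, D.~J. Hern\'andez, J.~Jeffries, L.~N\'u\~nez-Betancourt, P.~Teixeira, and E.~E. Witt, \emph{Bernstein's inequality and holonomicity for certain singular rings}, arXiv:2103.02986.

\bibitem[AHJ22]{AHJ22} \bysame, \emph{Bernstein--Sato functional equations, $V$-filtrations, and multiplier ideals of direct summands}, Commun. Contemp. Math. \textbf{24} (2022), arXiv:1907.10017.

\bibitem[AHN17]{AHN17} J.~\`Alvarez Montaner, C.~Huneke, and L.~N\'u\~nez-Betancourt, \emph{$D$-modules, Bernstein--Sato polynomials and $F$-invariants of direct summands}, Adv. Math. \textbf{321} (2017).

\bibitem[AJN21]{AJN21} J.~\`Alvarez Montaner, J.~Jeffries, and L.~N\'u\~nez-Betancourt, \emph{Bernstein--Sato polynomials in commutative algebra}, arXiv:2106.08830.

\bibitem[Ber72]{Ber72} I.~N. Bernstein, \emph{The analytic continuation of generalized functions with respect to a parameter}, Funct. Anal. Appl. \textbf{6} (1972).

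\bibitem[BGG72]{BGG72} I.~N. Bernstein, I.~M. Gelfand, and S.~I. Gelfand, \emph{Differential operators on a cubic cone}, Russian Math. Surveys \textbf{27} (1972).

\bibitem[BMR08]{BMR08} R.~Bezrukavnikov, I.~Mirkovi\'c, and D.~Rumynin, \emph{Localization of modules for a semisimple Lie algebra in prime characteristic}, Ann. of Math. \textbf{167} (2008).

\bibitem[BCHM10]{BCHM10} C.~Birkar, P.~Cascini, C.~D. Hacon, and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010).

\bibitem[BDPP13]{BDPP13} S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[BMS06]{BMS06} N.~Budur, M.~Musta\c{t}\u{a}, and M.~Saito, \emph{Bernstein--Sato polynomials of arbitrary varieties}, Compos. Math. \textbf{142} (2006).

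\bibitem[CP16]{CP16} F.~Campana and M.~P\u{a}un, \emph{Positivity properties of the bundle of logarithmic tensors on compact K\"ahler manifolds}, Compos. Math. \textbf{152} (2016).

\bibitem[Dir25]{Dir25} B.~Dirks, \emph{Multiplier modules, $V$-filtrations and Bernstein--Sato polynomials on singular ambient varieties}, arXiv:2510.25995.

\bibitem[DP26]{DP26} B.~Dirks and M.~Perlman, \emph{Microlocal Bernstein--Sato polynomials on singular ambient varieties}, arXiv:2607.06376.

\bibitem[FL26]{FL26} B.~Fu and J.~Liu, \emph{Hamiltonian reductions as affine closures of cotangent bundles}, arXiv:2601.03068.

\bibitem[GKKP11]{GKKP11} D.~Greb, S.~Kebekus, S.~J. Kov\'acs, and T.~Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011).

\bibitem[GZ17]{GZ17} V.~Guedj and A.~Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, European Mathematical Society, 2017.

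\bibitem[Gue16]{Gue16} H.~Guenancia, \emph{Semistability of the tangent sheaf of singular varieties}, Algebr. Geom. \textbf{3} (2016).

\bibitem[HM18]{HM18} J.-C. Hsiao and L.~F. Matusevich, \emph{Bernstein--Sato polynomials on normal toric varieties}, Michigan Math. J. \textbf{67} (2018).

\bibitem[JL24]{JL24} J.~Jeffries and D.~Lieberman, \emph{Sandwich Bernstein--Sato polynomials and Bernstein's inequality}, arXiv:2403.13146.

\bibitem[Kal06]{Kal06} D.~Kaledin, \emph{Symplectic singularities from the Poisson point of view}, J. Reine Angew. Math. \textbf{600} (2006).

\bibitem[Kas76]{Kas76} M.~Kashiwara, \emph{$B$-functions and holonomic systems}, Invent. Math. \textbf{38} (1976).

\bibitem[Kat70]{Kat70} N.~M. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem[KK12]{KK12} K.~Kaveh and A.~G. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

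\bibitem[Kol98]{Kol98} S.~Ko\l odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. \textbf{180} (1998).

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LM09]{LM09} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).

\bibitem[Lyu93]{Lyu93} G.~Lyubeznik, \emph{Finiteness properties of local cohomology modules}, Invent. Math. \textbf{113} (1993).

\bibitem[Mal21]{Mal21} D.~Mallory, \emph{Bigness of the tangent bundle of del Pezzo surfaces and $D$-simplicity}, Algebra Number Theory \textbf{15} (2021).

\bibitem[Mus22]{Mus22} M.~Musta\c{t}\u{a}, \emph{Bernstein--Sato polynomials for general ideals vs. principal ideals}, Proc. Amer. Math. Soc. \textbf{150} (2022).

\bibitem[Nam01]{Nam01} Y.~Namikawa, \emph{Extension of $2$-forms and symplectic varieties}, J. Reine Angew. Math. \textbf{539} (2001).

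\bibitem[Rei80]{Rei80} M.~Reid, \emph{Canonical $3$-folds}, Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers, Sijthoff \& Noordhoff, 1980.

\bibitem[Sch95]{Sch95} G.~W. Schwarz, \emph{Lifting differential operators from orbit spaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{28} (1995).

\bibitem[Tak07]{Tak07} S.~Takagi, \emph{Fujita's approximation theorem in positive characteristics}, J. Math. Kyoto Univ. \textbf{47} (2007).

\bibitem[Yau78]{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. \textbf{31} (1978).

\end{thebibliography}

\end{document}
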